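\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{out}{Outline}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}
\title{Compressing Simply Connected Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

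\begin{abstract}
By work of Stallings and Wall, a simply connected finite complex of dimension $n$ embeds up to homotopy in $\R^{2n-1}$. We show that arbitrarily many more dimensions can be saved with no further hypothesis on the complex. If $n$ is not a sum of fewer than $1000(c+2)^5$ signed powers of two, then the complex embeds up to homotopy in $\R^{2n-c}$. For almost all $n$ the saving is at least a constant multiple of $(\log n)^{1/5}$. As an application we obtain embeddings of simply connected Poincar\'e complexes and PL manifolds in the same dimensions. The proof is by fiberwise desuspension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a finite CW complex. An \emph{$h$-embedding} of $K$ in $\R^m$ is a compact codimension zero submanifold $U\subset \R^m$ together with a homotopy equivalence $K\to U$. When one exists we say that $K$ \emph{embeds up to homotopy} in $\R^m$. If $\dim K\le n$, general position provides an $h$-embedding in $\R^{2n+1}$. We ask how far it can be compressed.

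\medskip
\noindent\emph{Compression Problem:} Determine the largest integer $d(n)$ such that every simply connected finite complex of dimension $\le n$ embeds up to homotopy in $\R^{2n-d(n)}$.
\medskip

Stallings \cite{Stallings} and Wall \cite{Wall4} proved that an $r$-connected complex embeds up to homotopy in $\R^{2n-r}$, provided the codimension is at least three. Thus $d(n)\ge1$ for $n\ge4$. The obstruction to saving one more dimension was studied by Cooke \cite{Cooke} and Habegger \cite{Habegger}. When the ambient dimension is at least about $2(n-r)$, Connolly and Williams \cite{CW} and Klein \cite{Klein_sphere} reduce the problem to desuspending the Spanier--Whitehead dual of $K$. Klein and Peter \cite{KP} treat compression into an arbitrary manifold in the corresponding range, using fiberwise desuspension. In all of these results the number of dimensions saved is bounded in terms of $r$.

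Our main result has no such restriction. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. Let $\omega(n)$ be the least number of terms in an expression
\[
n=\pm2^{i_1}\pm\cdots\pm 2^{i_r}.
\]
Up to a factor of two, $\omega(n)$ is the number of runs of ones in the binary expansion.

\begin{bigthm}\label{thm:main}
Let $c\ge0$ and assume $\omega(n)\ge 1000(c+2)^5$. Then every simply connected finite complex of dimension $\le n$ has an $h$-embedding $U\subset\R^{2n-c}$, with $\partial U$ simply connected.
\end{bigthm}

\begin{bigcor}\label{cor:growth}
For all $n$ outside a set of density zero,
\[
\tfrac16(\log_2 n)^{1/5}\ \le\ d(n)\ \le\ 2\alpha(n)-1 .
\]
\end{bigcor}

The upper bound is classical and holds for all $n\ge2$. It shows that some arithmetic hypothesis on $n$ is unavoidable in Theorem \ref{thm:main}. To our knowledge, no unbounded lower bound for $d(n)$ has appeared before.

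\begin{ex}
The hypothesis on the fundamental group cannot be dropped for any $n$. An $h$-embedding of the $n$-fold product of $S^1\vee S^1$ in $\R^m$ gives an aspherical $m$-manifold whose fundamental group is a product of $n$ nonabelian free groups. By a theorem of Bestvina, Kapovich and Kleiner \cite{BKK}, this forces $m\ge 2n$.
\end{ex}

\subsection*{Manifolds and Poincar\'e complexes}
A long-standing conjecture asserts that every closed $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$; see \cite[\S2]{Skopenkov} for the history and the classical partial results. Cohen \cite{Cohen} proved the analogous statement for immersions of smooth manifolds. A general complex has no tangent bundle, and our argument makes no use of Cohen's theorem. It therefore applies to manifolds that admit no smoothing.

\begin{bigcor}\label{cor:manifolds}
Let $n$ and $c$ be as in Theorem \ref{thm:main}. Every simply connected finite Poincar\'e complex of dimension $n$ has a Poincar\'e embedding in $S^{2n-c}$. Every simply connected closed PL $n$-manifold has a PL embedding in $\R^{2n-c}$.
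\end{bigcor}

\begin{rem}
We do not solve the Compression Problem completely, nor do we prove the embedding conjecture. The two bounds in Corollary \ref{cor:growth} have different orders of growth. Moreover, Theorem \ref{thm:main} says nothing when $\alpha(n)$ is large but $\omega(n)$ is small, as happens for $n=2^r-1$.
\end{rem}

\subsection*{The method}
To embed $K$ it suffices to desuspend its dualizing spectrum fiberwise, together with its fundamental class. The obstruction to doing so is a function of a class of degree $n$, with values in a group that depends only on low dimensional information about $K$.

The suspension of a space maps trivially in homology to a low Postnikov section, except in degrees with few binary digits. This phenomenon goes back to Massey \cite{Massey} and Brown and Gitler \cite{BG}, and was put in unstable form by Goerss, Lannes and Morel \cite{GLM}. We use Ganea's filtration to obtain a version that can be iterated.

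The difficulty is that suspension destroys the diagonal of $K$, and the diagonal is what governs fiberwise objects. We therefore resolve the dualizing spectrum by a cobar construction. We cut each term into blocks in all possible ways, and then suspend and truncate each block separately. Every diagonal map takes place inside a single block, so it survives this process.

\begin{out}
\S\ref{sec:prelim} fixes notation. In \S\ref{sec:obstruction} we define the obstruction and show that its vanishing produces an $h$-embedding. \S\ref{sec:ganea} concerns the Ganea filtration of a Postnikov section. In \S\ref{sec:cobar} we cut the cobar construction into blocks. The results above are proved in \S\ref{sec:proof}.
\end{out}

\section{Preliminaries}\label{sec:prelim}

We work in the $\infty$-categories of spaces and spectra, so all limits and colimits are homotopical. An object is \emph{$b$-connective} if its homotopy groups vanish below degree $b$. A map is \emph{$b$-connected} if its fibers are $b$-connective. Postnikov sections are written $\tau_{\le b}$, and $\Sigma^\infty$ is sometimes omitted.

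The function $\omega$ is defined on all integers. It satisfies
\[
\omega(d+d')\le\omega(d)+\omega(d'),\quad \omega(2d)\le\omega(d)=\omega(-d),\quad \omega(d)\le\alpha(|d|)\le |d|.
\]

\subsection*{Filtrations}
Let $X_0\to\cdots\to X_r$ be maps of filtered spectra, each having $r$ layers. Suppose every map is zero on $\pi_n$ of every layer. Then each map raises filtration on $\pi_n$, so the composite is zero on $\pi_n$. We call this the \emph{nilpotence principle}.

Let $\cD$ be a diagram of spectra on a finite poset of dimension $\le q$. Then $\lim \cD$ has a natural filtration with layers
\begin{equation}\label{eq:BK}
\Sigma^{-\ell}\prod_{v_0<\cdots<v_\ell}\cD(v_\ell),\qquad 0\le\ell\le q .
\end{equation}
In particular, forming the limit lowers connectivity by at most $q$.

\subsection*{The norm}
Let $G$ be the group of order two. Let $\sigma$ be its sign representation, put $\rho=1+\sigma$, and let $a\colon S^0\to S^\sigma$ be the inclusion. All $G$-spectra are genuine. Statements about their connectivity refer to the underlying spectra. There is a natural cofiber sequence
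\[
V_{hG}\to V^G\to\Phi V
\]
of colimit preserving functors, where $\Phi$ denotes geometric fixed points.

The norm $N$ is a symmetric monoidal functor from spectra to $G$-spectra \cite{HHR}. The underlying spectrum of $NF$ is $F\wedge F$. One has $\Phi NF=F$ and $NS^k=S^{k\rho}$. For a based space $A$ with trivial action, the diagonal is a $G$-map $\Delta\colon A\to NA$ which induces the identity on $\Phi$. Taking $A=\Omega^\infty F$ and applying the counit gives a natural map
\begin{equation}\label{eq:P2}
\Sigma^\infty\Omega^\infty F\to (NF)^G .
\end{equation}
This is the second Goodwillie approximation of $\Sigma^\infty\Omega^\infty$. It is $3k$-connected when $F$ is $k$-connective and $k\ge1$; see \cite{AK}, \cite{Kuhn}. We denote its adjoint by
\[
\delta\colon\Omega^\infty F\to\Omega^\infty(NF)^G .
\]
On $\pi_m$ it is given by $\delta(x)=N(x)\circ a^m$.

\subsection*{Duality}
From now on $K$ is a simply connected finite complex of dimension $\le n$. Let $p\colon K\to\ast$ be the projection. For a parametrized spectrum $F$ over $K$ we write $p_!F$ for its colimit. We write $p^*$ for the constant functor. Applying $N$ fiberwise, we have an assembly map $p_!NF\to Np_!F$, which induces the identity on $\Phi$.

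Choose a simplicial model for $K$ of dimension $\le n$, and let $M\simeq K$ be its regular neighborhood in $\R^d$, with $d$ large. Let $S_K\partial M$ be the unreduced fiberwise suspension of $\partial M\to K$, based at one of its two sections. Set
\[
E=\Sigma^{n-d}\Sigma^\infty_K S_K\partial M,\qquad \bar E=p_!E=\Sigma^{n-d}M/\partial M .
\]
Up to a shift, $E$ is the dualizing spectrum of $K$ \cite{Klein_dual}. Its fibers are connective, because $(M,\partial M)$ is $(d-n-1)$-connected. The collapse map $S^d\to M/\partial M$ defines the \emph{fundamental class}
\[
x\in\pi_n\bar E.
\]

A map out of $\Sigma^\infty_KS_K\partial M$ is a section over $M$ that is trivialized over $\partial M$. Hence Poincar\'e duality for the parallelized manifold $M$ gives the following two facts.
\begin{itemize}
\item[(D1)] For every parametrized spectrum $F$, the assignment $f\mapsto f_*x$ is an isomorphism $[E,F]_K\cong\pi_n p_!F$.
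\item[(D2)] Cap product with $x$ is an isomorphism $H^j(K;\Z)\cong H_{n-j}(\bar E;\Z)$.
\end{itemize}

\section{The obstruction}\label{sec:obstruction}

We will need to compare the embedding obstruction with several approximations to it, so we define it in some generality. The use of $G$-spectra to encode Hopf invariants follows Crabb and Ranicki \cite{CR}.

\begin{defn}
A \emph{triple} is a diagram of $G$-spectra
\[
Z\to Z_0\leftarrow NE_0
\]
in which the second map is an equivalence on $\Phi$. Its \emph{fiber} $R$ is the fiber of the first map. A morphism of triples is a map of diagrams whose third component is the norm of a map of spectra.
\end{defn}

For $k\ge0$ write $V[k]=V\wedge S^{k\rho}$. Let $P$ be the pullback of
\[
Z_0[k]^G\to\Sigma^kE_0\leftarrow\Sigma^k\Phi Z .
\]
The fiber of the evident map $Z[k]^G\to P$ is $R[k]_{hG}$. The map $\delta$ for the spectrum $\Sigma^kE_0$ supplies a section $\Omega^\infty\Sigma^k\Phi Z\to\Omega^\infty P$. Compose it with the boundary map $P\to\Sigma R[k]_{hG}$ and apply $\pi_{n+k}$. The result is a homomorphism
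\[
o_k\colon\pi_n\Phi Z\to\pi_{n-1}(R\wedge S^{k\sigma})_{hG},
\]
which is natural in the triple.

By construction, if $o_k(z)=0$, then $z$ lifts to a class in $\pi_{n+k}Z[k]^G$ whose image in $Z_0[k]^G$ is the image of $\delta(z)$. The formula $\delta(z)=N(z)\circ a^{n+k}$ shows that $o_k=a_*\circ o_{k-1}$.

\begin{lem}\label{lem:formal}
Let $k\ge1$ and put $w=n-k$.
\begin{enumerate}
\item A $w$-connected $G$-map $R\to R'$ induces an injection on the groups $\pi_{n-1}(-\wedge S^{k\sigma})_{hG}$.
\item If the fiber $R$ of a triple is $b$-connective, with $b\le w$, then $2^{w-b}o_k=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the fiber of the induced map of homotopy orbits is $n$-connective.

For (2), part (1) allows us to project $R$ to the truncation $\tau_{\le w-1}R$ of its underlying spectrum with $G$-action. Then $o_k$ factors through
\[
\pi_{n-1}(\tau_{\le w-1}R\wedge S^{(k-1)\sigma})_{hG}.
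\]
This group has a filtration by subquotients of the groups $H_{w-j}(G;\pi_jR)$ for $b\le j<w$, with the action twisted by a sign. Each of these is killed by $2$.
\end{proof}

The \emph{basic triple} of $K$ is
\[
p_!NE\to N\bar E = N\bar E .
\]
Here $\Phi Z=\bar E$, so $o_k(x)$ is defined. To exploit its vanishing we need a desuspension device. The following is a form of the one used in \cite{Klein_moduli} and \cite[\S3]{KP}.

Let $F$ be a spectrum and let $s\colon F\to (NF)^G$ be a section of the map to $\Phi NF=F$. Define $T(F,s)$ to be the fiber of
\[
\Omega^\infty F\xrightarrow{\ \delta\ }\Omega^\infty(NF)^G\to\Omega^\infty\cofib(s).
\]
A based map $A\to T(F,s)$ thus amounts to a map $f\colon\Sigma^\infty A\to F$ together with a lift of $N(f)\circ\Delta$ through $s$. Applying $\Phi$ shows that the lift is homotopic to $f$.

\begin{lem}\label{lem:desuspend}
If $F$ is $k$-connective and $k\ge2$, then the canonical map $\Sigma^\infty T(F,s)\to F$ is $(3k-1)$-connected.
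\end{lem}

\begin{proof}
Write $T=T(F,s)$ and $D=\cofib(s)$. Since $D\simeq(NF)_{hG}$, it is $2k$-connective. Hence $T$ is $k$-connective.

By Ganea's theorem \cite{Ganea}, the fiber of $(\Omega^\infty F)/T\to\Omega^\infty D$ is the join $T*\Omega\Omega^\infty D$. This join is $3k$-connective. It follows that $\Sigma^\infty(\Omega^\infty F)/T\to D$ is $3k$-connected.

Now map the cofiber sequence
\[
\Sigma^\infty T\to\Sigma^\infty\Omega^\infty F\to\Sigma^\infty(\Omega^\infty F)/T
\]
to the cofiber sequence $F\to(NF)^G\to D$. The middle map is \eqref{eq:P2}, and it is $3k$-connected as well. The lemma follows.
\end{proof}

\begin{prop}\label{prop:criterion}
Assume $2k\ge n+2$ and $n+k\ge5$. If $o_k(x)=0$ for the basic triple, then $K$ has an $h$-embedding $U\subset\R^{n+k+1}$ with $\partial U$ simply connected.
\end{prop}

\begin{proof}
Put $m=n+k$, so that $m\le 3k-2$. Put $\cE=\Sigma^kE$ and $\bar\cE=p_!\cE$, and regard $x$ as an element of $\pi_m\bar\cE$.

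\smallskip\noindent\emph{Step 1: a fiberwise desuspension.}
By hypothesis there is a class $y\in\pi_m\,p_!(N\cE)^G$ which lifts $x$ and assembles to $\delta(x)\in\pi_m(N\bar\cE)^G$. By (D1), $y=s_*x$ for some parametrized map $s\colon\cE\to(N\cE)^G$. By (D1) again, $s$ is a section.

Form $T'=T(\cE,s)$ fiberwise. This is a retractive space over $K$ with $k$-connective fibers. By Lemma \ref{lem:desuspend}, the map $\Sigma^\infty T'/K\to\bar\cE$ is $(3k-1)$-connected.

\smallskip\noindent\emph{Step 2: the fundamental class desuspends.}
Let $\bar s\colon\bar\cE\to(N\bar\cE)^G$ be $p_!s$ followed by assembly. It is a section, and $\bar s_*x=\delta(x)$. Hence $x$ lifts to $\pi_mT(\bar\cE,\bar s)$.

The diagonal of $T'/K$ is the assembly of the fiberwise diagonal of $T'$. So the description of maps into $T(-,-)$ yields a map
\[
T'/K\to T(\bar\cE,\bar s)
\]
over $\Omega^\infty\bar\cE$. Both spaces are simply connected, and Lemma \ref{lem:desuspend} shows that the map is $(3k-2)$-connected. Therefore $x$ is represented by an unstable map $S^m\to T'/K$.

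\smallskip\noindent\emph{Step 3: a Poincar\'e pair.}
By (D2), $H_i(T',K;\Z)\cong H^{m-i}(K;\Z)$ for $i\le m$. These groups are finitely generated, and the one in degree $m$ is $\Z$. Since $T'$ is simply connected, we can attach finitely many cells of dimensions between $k$ and $m$ to $K$ so as to obtain a complex $T$ with a map $T\to T'$ that is an isomorphism on $H_i(-,K;\Z)$ for $i\le m$. This map is $m$-connected, so $x$ is represented by a map
\[
\xi\colon S^m\to T/K.
\]

Replace the retraction $T\to K$ by an inclusion. Then $H_{i+1}(K,T;\Z)=H_i(T,K;\Z)$. By (D2), cap product with the class of $\xi$ gives isomorphisms
\[
H^j(K;\Z)\cong H_{m+1-j}(K,T;\Z).
\]
Thus $(K,T)$ is a Poincar\'e pair of dimension $m+1$, and both of its spaces are simply connected.

\smallskip\noindent\emph{Step 4: the complement.}
We follow Browder \cite{Browder_ICM}. Put $C=(T/K)\cup_\xi e^{m+1}$. The homotopy pushout of $K\leftarrow T\to T/K$ is contractible, so
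\[
K\cup_TC\simeq S^{m+1}.
\]
We have $H_m(C;\Z)=H_{m+1}(C;\Z)=0$. Hence the fundamental class of the sphere restricts to a fundamental class of $(K,T)$. It follows that $(C,T)$ is also a Poincar\'e pair \cite[I.3.2]{Browder_book}.

The spaces $K$, $T$, $C$ are finite and simply connected, and $m+1\ge6$. Under these conditions the codimension one splitting theorem \cite{Browder_split}, \cite[Th.~12.1]{Wall_book} realizes the decomposition by smooth submanifolds of $S^{m+1}$. In particular, there is a compact codimension zero $U\subset S^{m+1}$ with $(U,\partial U)\simeq(K,T)$. It misses a point, so it lies in $\R^{m+1}$.
\end{proof}

\section{The Ganea filtration of a Postnikov section}\label{sec:ganea}

For the rest of the paper, homology and cohomology have coefficients in $\F_2$.

Let $A$ be a connected commutative Hopf algebra of finite type over $\F_2$. By Borel's theorem, $A$ is a tensor product of algebras of the form $\F_2[u]$ and $\F_2[u]/(u^{2^r})$. Its Poincar\'e series can therefore be written uniquely as
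\[
\prod_{d\ge1}(1+z^d)^{e_d(A)},\qquad e_d(A)\ge0,
\]
and $e_d(A)>0$ whenever $A$ has a generator of degree $d$. If $B\subset A$ is a sub-Hopf algebra, then $A$ is free over $B$, so $e_d(A)=e_d(B)+e_d(A/\!/B)$. For these facts see \cite{MM}.

\begin{lem}\label{lem:series}
Let $\Lambda$ be a connected loop space whose homotopy groups are finitely generated and vanish above degree $H$. Then $e_d(H^*\Lambda)=0$ unless $\omega(d)\le H+2$.
\end{lem}

\begin{proof}
We use the Eilenberg--Moore argument of Moore and Smith \cite{MS}. Each stage of the Postnikov tower of $\Lambda$ is a fibration of loop spaces and loop maps
\[
\Lambda'\to\Lambda''\to K(\pi,i+1),\qquad 1\le i\le H .
\]
By Serre \cite{Serre}, $A=H^*K(\pi,i+1)$ is a polynomial algebra, and its generators lie in degrees $d$ with $\alpha(d)\le i+1$. So $e_d(A)=0$ unless $\alpha(d)\le i+1$.

Let $\Gamma$ be the Hopf kernel of $A\to H^*\Lambda''$, and let $I$ be the image. Then $\Gamma$ is polynomial, since it has no nilpotent elements. The $E_2$-term of the Eilenberg--Moore spectral sequence is
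\[
\Tor_A(H^*\Lambda'',\F_2)=(H^*\Lambda''/\!/I)\otimes\Tor_\Gamma(\F_2,\F_2).
\]
The second factor is exterior, with one generator of total degree $d-1$ for each generator of $\Gamma$ of degree $d$. The $E_2$-term is generated in homological degrees $0$ and $1$, so the spectral sequence collapses. Hence
\[
e_d(H^*\Lambda')\le e_d(H^*\Lambda'')+e_{d+1}(A).
\]
Since $\omega(d)\le\alpha(d+1)+1$, the lemma follows by induction up the tower.
\end{proof}

For a connected based space $V$, let
\[
\Sigma\Omega V=G_1V\to G_2V\to\cdots\to V
\]
be the Ganea filtration \cite{Ganea}. Thus $G_{j+1}V$ is obtained from $G_jV$ by coning off the fiber of $G_jV\to V$. It is equivalent to the filtration of the bar construction on $\Omega V$ by length. For a $3$-connected space $W$ define
\[
B_jW=\Sigma G_j(\Omega W).
\]
We obtain natural maps
\[
\Sigma^2\Omega^2W=B_1W\to B_2W\to\cdots\xrightarrow{\ \epsilon\ } W .
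\]

\begin{prop}\label{prop:ghost}
Let $W$ be $3$-connected, with finitely generated homotopy groups that vanish above degree $H$. Then the map $\tilde H_D(B_jW)\to\tilde H_D(B_{j+1}W)$ is zero unless $\omega(D)\le j(H+2)$.
\end{prop}

\begin{proof}
Put $A=H_*(\Omega^2W)$. This Hopf algebra is commutative, and it has the same Poincar\'e series as $H^*(\Omega^2W)$. By Lemma \ref{lem:series}, it is a tensor product of monogenic algebras on generators whose degrees $d$ satisfy $\omega(d)\le H$.

Consider $\Tor^A(\F_2,\F_2)$. Each generator of degree $d$ contributes an exterior algebra on a class of bidegree $(1,d)$. If the generator has height $2^r$, it also contributes a divided power algebra on a class of bidegree $(2,2^rd)$. Hence every internal degree occurring in $\Tor_i^A$ is a sum of at most $i$ numbers with $\omega\le H$.

Filter $G_{j+1}(\Omega W)$ by the spaces $G_i(\Omega W)$. In the associated spectral sequence, $E^2_{i,*}=\Tor^A_{i,*}(\F_2,\F_2)$ for $i\le j$. The image of the homology of $G_j(\Omega W)$ has filtration $\le j$. So the map in the statement can be nonzero only when $D=1+i+D'$, where $1\le i\le j$ and $\omega(D')\le iH$. In that case $\omega(D)\le j(H+2)$.
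\end{proof}

\subsection*{Products}
Ganea's construction makes $B_j$ a pointed continuous functor. It therefore has natural and associative assembly maps $B_jW\wedge A\to B_j(W\wedge A)$. The composites
\begin{equation}\label{eq:pairing}
B_jW\wedge B_jW'\xrightarrow{1\wedge\epsilon}B_jW\wedge W'\to B_j(W\wedge W')
\end{equation}
are associative. Indeed, either way of multiplying several factors applies $\epsilon$ to all but the first and then assembles. So $B_j$ is a nonunital lax monoidal functor. The transformations $B_j\to B_{j+1}$ and $\epsilon$ are monoidal. No symmetry is claimed or needed.

For $t\ge4$ there is a natural section of $\epsilon$,
\begin{equation}\label{eq:section}
S^t\wedge A\to\Sigma^2\Omega^2(S^t\wedge A)=B_1(S^t\wedge A),
\end{equation}
defined using the first two suspension coordinates. The pairing \eqref{eq:pairing} also uses only the first factor. Hence \eqref{eq:section} is compatible with smash products.

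\section{Cutting the cobar construction}\label{sec:cobar}

Fix $w\ge1$, and set
\[
[w]=\{0,\dots,w\},\qquad h=6w+4,\qquad k=n-w .
\]
We assume $k\ge1$. Let $\cS$ be the poset of nonempty subsets of $[w]$.

\subsection*{The cobar construction}
Let $\T=p^*p_!$, a monad on parametrized spectra over $K$. Its unit gives a cube $S\mapsto\T^SE$, indexed by the subsets $S\subset[w]$, where $\T^S$ has one copy of $\T$ for each element of $S$. Put
\[
C(S)=p_!\T^SE=K^S_+\wedge\bar E .
\]
The map of $C$ that adjoins an element $i$ to $S$ has an explicit description. If $S$ has an element larger than $i$, the new coordinate is a copy of the coordinate indexed by the next such element. Otherwise the new coordinate is supplied by the diagonal $\bar E\to K_+\wedge\bar E$.

Define cubes of $G$-spectra
\[
\cY_1(S)=p_!N\T^SE,\qquad \cY_0(S)=NC(S),
\]
and put $Z_i=\lim_{\cS}\cY_i$ for $i=0,1$. Assembly gives a map $\cY_1\to\cY_0$, which is the identity of $C$ on $\Phi$. We obtain a triple
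\begin{equation}\label{eq:triple1}
Z_1\to Z_0\leftarrow N(\textstyle\lim_\cS C).
\end{equation}
The values of the cubes at $S=\emptyset$ give a morphism from the basic triple to \eqref{eq:triple1}. Let $x_1\in\pi_n\lim_\cS C$ be the image of $x$.

\begin{lem}\label{lem:cobar}
If $o_k(x_1)=0$ for the triple \eqref{eq:triple1}, then $o_k(x)=0$ for the basic triple.
\end{lem}

\begin{proof}
Let $\mathbb I$ be the fiber of the unit $\mathrm{id}\to\T$. Up to homotopy, $K$ has one $0$-cell and no $1$-cells. So $\mathbb I$ raises fiberwise connectivity by one, while $\T$ preserves it.

The total fiber of an $r$-dimensional face of the cube $\T^SE$ is obtained from $E$ by applying $r$ copies of $\mathbb I$ and some copies of $\T$. It is therefore $r$-connective. The same is true for the faces of $C$.

The fiber of a smash product $f\wedge g$ of two maps is an extension of two terms. Each term is the fiber of one map smashed with the source or target of the other. Apply this in each of the $w+1$ directions. We find that the total fiber of $S\mapsto\T^SE\wedge\T^SE$ is a finite extension of smash products of total fibers of two faces, whose dimensions add up to $w+1$. So it is $(w+1)$-connective. The same argument applies to $S\mapsto C(S)\wedge C(S)$.

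Thus the maps $p_!NE\to Z_1$ and $N\bar E\to Z_0$ are $(w+1)$-connected. The induced map on the fibers of the two triples is then $w$-connected, and Lemma \ref{lem:formal}(1) applies.
\end{proof}

This lemma is the only place, outside of Proposition \ref{prop:criterion}, where the simple connectivity of $K$ matters.

\subsection*{Blocks}
Let $\cP$ be the set of pairs $(U,S)$ with $S\in\cS$ and $U\subset S$. We call the elements of $U$ \emph{cuts}. Order $\cP$ by
\[
(U,S)\le(U',S')\quad\text{if}\quad S\subset S'\ \text{ and }\ U\supset U' .
\]
The number $|S|-|U|$ increases strictly along chains, so $\dim\cP\le w+1$.

Let $\cP_0\cong\cS$ be the subposet where $U=\emptyset$, and let $\cP_+$ be its complement. The projections $\cP\to\cS$ and $\cP_+\to\cS$ are initial functors. To see this, fix $S_0\in\cS$ and consider the pairs with $S\subset S_0$. In $\cP$ they have the largest element $(\emptyset,S_0)$. In $\cP_+$ they form the poset of intervals in the contractible poset of nonempty subsets of $S_0$.

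Suppose $U=\{u_1<\cdots<u_q\}$, and put $u_0=-1$. Define
\[
t_l=4(u_l-u_{l-1}),\qquad A_l=K_+^{S\cap(u_{l-1},u_l]},\qquad V=K_+^{S\cap(u_q,w]}\wedge\bar E,
\]
for $1\le l\le q$. Then
\[
C(S)=A_1\wedge\cdots\wedge A_q\wedge V,\qquad q\le w+1,\qquad \textstyle\sum_l t_l\le4w+4 .
\]

The point of this definition is the following. Since $u_l\in S$, an element adjoined to $S$ in the interval $(u_{l-1},u_l]$ copies a coordinate from the same interval. So enlarging $S$ induces a map of based spaces on each $A_l$ and a map of connective spectra on $V$. Deleting a cut smashes two adjacent blocks together. If both are spaces, their numbers $t_l$ are added.

Consider pairs $(t,A)$, where $t$ is a positive multiple of $4$ and $A$ is a finite based complex. They form a nonunital monoidal category under
\[
(t,A)\otimes(t',A')=(t+t',A\wedge A'),
\]
which acts on connective spectra by smash product with $A$.

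\begin{defn}
A \emph{substitution} consists of a nonunital lax monoidal functor $M$ defined on the pairs $(t,A)$, a functor $M'$ defined on connective spectra, and a coherently associative natural action
\[
M(t,A)\wedge M'(V)\to M'(A\wedge V).
\]
The functors take values either in spectra or in $G$-spectra.
\end{defn}

By the preceding discussion, a substitution determines a diagram on $\cP$,
\[
(U,S)\mapsto M(t_1,A_1)\wedge\cdots\wedge M(t_q,A_q)\wedge M'(V),
\]
and a map of substitutions determines a map of diagrams.

\subsection*{Three substitutions}
Put
\[
W(t,A)=\tau_{\le t+h}(S^t\wedge A).
\]
The map $S^{t+t'}\wedge A\wedge A'\to W(t,A)\wedge W(t',A')$ is an equivalence after applying $\tau_{\le t+t'+h}$. The map $A\wedge V\to\Sigma^{-t}W(t,A)\wedge\tau_{\le h}V$ is an equivalence after applying $\tau_{\le h}$. So these truncations are localizations compatible with the products. By \cite[Prop.~2.2.1.9]{Lurie}, $W$ is lax monoidal and there is a coherent action
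\begin{equation}\label{eq:action}
\Sigma^{-t}W(t,A)\wedge\tau_{\le h}V\to\tau_{\le h}(A\wedge V).
\end{equation}
We define diagrams on $\cP$ by the following substitutions.
\[
\begin{array}{c|c|c}
\text{diagram}&M(t,A)&M'(V)\\ \hline
\cY & S^{-t\rho}\wedge (S^t\wedge A) & NV\\
\cY' & S^{-t\rho}\wedge W(t,A) & N\tau_{\le h}V\\
\cD_j\ \ (j\ge1) & \Sigma^{-t}B_jW(t,A) & \tau_{\le h}V
\end{array}
\]

The first two rows take values in $G$-spectra, with $G$ acting trivially on the spaces $S^t\wedge A$ and $W(t,A)$. Their actions come from the diagonal of these spaces. For a based space $X$, this is a monoidal natural map
\[
S^{-t\rho}\wedge X\to N(\Sigma^{-t}X).
\]
In the second row we follow it by the norm of \eqref{eq:action}.

The third row takes values in spectra. Its product comes from \eqref{eq:pairing}. Its action is $\epsilon$ followed by \eqref{eq:action}.

Truncation gives a map $\cY\to\cY'$. We have $\Phi\cY(U,S)=C(S)$. By \eqref{eq:section}, the induced map on $\Phi$ factors as a sequence of maps of diagrams
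\begin{equation}\label{eq:factor}
\Phi\cY\to\cD_1\to\cD_2\to\cdots\to\Phi\cY' .
\end{equation}

Put $Z=\lim_\cP\cY$, $Z'=\lim_\cP\cY'$ and $Z_0'=\lim_{\cP_0}\cY'$. The restriction of $\cY$ to $\cP_0$ is $\cY_0$. So restriction gives triples
\begin{gather}
Z\to Z_0\leftarrow N(\textstyle\lim_\cS C),\label{eq:triple2}\\
Z'\to Z'_0\leftarrow N(\textstyle\lim_\cS\tau_{\le h}C),\label{eq:triple3}
\end{gather}
and a morphism from the first to the second. Since $\cP\to\cS$ is initial, $\Phi Z=\lim_\cS C$. We may therefore regard $x_1$ as an element of $\pi_n\Phi Z$. Let $x'\in\pi_n\Phi Z'$ be its image.

\begin{prop}\label{prop:divisible}
If $x'$ is divisible by $2^{6w+5}$, then $o_k(x)=0$ for the basic triple.
\end{prop}

\begin{proof}
Let $R$ and $R'$ be the fibers of \eqref{eq:triple2} and \eqref{eq:triple3}.

\smallskip\noindent\emph{The obstruction vanishes for \eqref{eq:triple3}.}
The underlying spectrum of $S^{-t\rho}\wedge W(t,A)$ is $(-t)$-connective. So every vertex of $\cY'$ is $(-4w-4)$-connective, and those on $\cP_0$ are connective. By \eqref{eq:BK}, $Z'$ is $(-5w-5)$-connective and $Z_0'$ is $(-w)$-connective. Hence $R'$ is $(-5w-5)$-connective. Lemma \ref{lem:formal}(2) gives $2^{6w+5}o_k=0$, and therefore $o_k(x')=0$.

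\smallskip\noindent\emph{It vanishes for \eqref{eq:triple2}.}
The map
\[
S^{-t\rho}\wedge(S^t\wedge A)\to S^{-t\rho}\wedge W(t,A)
\]
is $(h+1-t)$-connected, and $NV\to N\tau_{\le h}V$ is $(h+1)$-connected. So $\cY\to\cY'$ is $(h-4w-3)$-connected at every vertex, and $(h+1)$-connected on $\cP_0$. By \eqref{eq:BK}, the map $Z\to Z'$ has connectivity at least $h-5w-4=w$. The map $Z_0\to Z_0'$ has connectivity at least $h+1-w>w$. Thus $R\to R'$ is $w$-connected. By Lemma \ref{lem:formal}(1), $o_k(x_1)=0$ for \eqref{eq:triple2}.

\smallskip\noindent\emph{It vanishes for \eqref{eq:triple1}.}
We construct a morphism from \eqref{eq:triple2} to \eqref{eq:triple1} which is the identity on $\Phi$.

The diagonal of $S^t\wedge A$ is $a^t\wedge\Delta$. Hence the maps $a^t\colon S^{-t\sigma}\wedge A\to A$ define a map from $\cY$ to the diagram
\[
(U,S)\mapsto K_+^{S\cap[0,u_q]}\wedge NV .
\]
The right side is the colimit, over the space $K^{S\cap[0,u_q]}$, of the fiberwise norm of the constant parametrized spectrum $V$. The structure maps are induced by maps of these spaces together with maps of the parametrized spectra over them. Assembly along the map to a point therefore gives a natural map to $\cY_0(S)$. It is the identity on $\cP_0$.

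On $\cP_+$ the space $K^{S\cap[0,u_q]}$ also projects to its first coordinate $K$. This projection commutes with the structure maps, because a new first coordinate is a copy of the old one. The pushforward of the constant spectrum $V$ along it is $\T^SE$. So on $\cP_+$ the map to $\cY_0(S)$ factors naturally through $\cY_1(S)$.

Both $\cP\to\cS$ and $\cP_+\to\cS$ are initial. Passing to limits, we find that $Z\to Z_0$ factors as $Z\to Z_1\to Z_0$, and that $\Phi Z\to\Phi Z_1$ is the identity of $\lim_\cS C$. By naturality, $o_k(x_1)=0$ for \eqref{eq:triple1}. Now apply Lemma \ref{lem:cobar}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $w=c+1$ in \S\ref{sec:cobar}, so that $n+k+1=2n-c$. We have $n\ge\omega(n)\ge1000(w+1)^5$, so the numerical hypotheses of Proposition \ref{prop:criterion} hold. By Propositions \ref{prop:criterion} and \ref{prop:divisible}, it suffices to show that $x'$ is divisible by $2^e$, where $e=6w+5$.

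Let $S/2^e$ be the Moore spectrum, and set
\[
J=2e(h+2),\qquad L=(w+2)J .
\]
Then $L=12(w+1)(w+2)(6w+5)\le 99(w+1)^3$.

Fix a vertex $(U,S)\in\cP$, and write
\[
\cD_j(U,S)=X_j\wedge\tau_{\le h}V,\qquad X_j=\bigwedge_{l=1}^q\Sigma^{-t_l}B_jW(t_l,A_l).
\]

\medskip\noindent\emph{Claim:} For $1\le j\le L$, the map $H_D(X_j)\to H_D(X_{j+1})$ is zero whenever $|D-n|\le h+1$.
\medskip

Each space $W(t_l,A_l)$ is $3$-connected. Its homotopy groups are finitely generated and vanish above degree $t_l+h\le10w+8$. Suppose the map is nonzero in degree $D$. By the K\"unneth theorem and Proposition \ref{prop:ghost},
\[
D=\sum_{l=1}^q(D_l-t_l),\qquad\text{with}\quad \omega(D_l)\le L(10w+10).
\]
If also $|D-n|\le h+1$, then $n$ differs from $\sum_l D_l$ by at most $(4w+4)+(h+1)=10w+9$. Therefore
\[
\omega(n)\le 10(w+1)^2L+10w+9<1000(w+1)^5 .
\]
This contradicts the hypothesis on $n$ and proves the claim.

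The spectrum $\tau_{\le h}V\wedge S/2^e$ has homotopy groups only in degrees $0,\dots,h+1$, and each of them is killed by $2^{2e}$. It therefore has a filtration with $J$ layers, each of which is a sum of copies of $\Sigma^iH\F_2$ for some $0\le i\le h+1$. Smash this filtration with the spectra $X_j$. By the claim and the nilpotence principle, the map
\[
\cD_j(U,S)\wedge S/2^e\to\cD_{j+J}(U,S)\wedge S/2^e
\]
is zero on $\pi_{n+\ell}$ for $0\le\ell\le w+1$, provided $j+J\le L+1$. This holds at every vertex of $\cP$.

Next, apply the nilpotence principle to the filtration \eqref{eq:BK} of a limit over $\cP$. That filtration has $w+2$ layers, and $L=(w+2)J$. We conclude that
\[
\pi_n(\textstyle\lim_\cP\cD_1\wedge S/2^e)\to\pi_n(\lim_\cP\cD_{L+1}\wedge S/2^e)
\]
is zero. By the factorization \eqref{eq:factor}, the image of $x'$ in $\pi_n(\Phi Z'\wedge S/2^e)$ vanishes. Hence $x'$ is divisible by $2^e$, as required.
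\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
An integer $0\le n<2^b$ has a shortest signed binary expression whose exponents are distinct and at most $b$. So the number of such $n$ with $\omega(n)\le b/5$ is at most
\[
\sum_{i\le b/5}2^i\binom{b+1}{i}=O(2^{0.93\,b}).
\]
Thus $\omega(n)\ge\frac15\log_2n$ outside a set of density zero. Since $5000^{1/5}<6$, Theorem \ref{thm:main} gives the lower bound for all large $n$ outside this set.

For the upper bound, first suppose that $n$ is even. Let $P$ be the product of the spaces $\mathbb{CP}^{2^{i-1}}$, taken over the powers $2^i$ in the binary expansion of $n$. Its normal Stiefel--Whitney class in degree $n-2\alpha(n)$ is nonzero.

Suppose $U\subset S^m$ is an $h$-embedding of $P$. The normal classes are computed by applying Steenrod squares to the Thom class in $H^{m-n}(U,\partial U)$. This class has square zero, since it restricts to zero on $U$. Hence the normal classes vanish in degrees $\ge m-n$, and so $m\ge2n-2\alpha(n)+1$.

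If $n$ is odd, the example of dimension $n-1$ gives the same inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:manifolds}]
A simply connected finite Poincar\'e complex $K$ of dimension $n$ is homotopy equivalent to a complex of dimension $n$. Let $U\subset S^{2n-c}$ be the $h$-embedding given by Theorem \ref{thm:main}. Both $U$ and $\partial U$ are simply connected. By Spivak's theorem \cite{Spivak}, the homotopy fiber of $\partial U\to U$ is then $S^{n-c-1}$. Thus $U$ and its complement constitute a Poincar\'e embedding of $K$.

If $K$ is a closed PL manifold, we apply the Browder--Casson--Haefliger--Sullivan--Wall theorem \cite[Chap.~11]{Wall_book}. It says that a Poincar\'e embedding of a closed PL manifold in a sphere, in codimension at least three, is realized by a PL embedding. Whitehead torsion plays no role, since all the spaces are simply connected.
\end{proof}

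\end{document}
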